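\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{para}[theorem]{}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bF}{\mathbb F}
\newcommand{\bC}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\pdiv}{\mathscr G}
\newcommand{\bbL}{\mathbf L}
\newcommand{\bbH}{\mathbf H}
\newcommand{\be}{\mathbf e}
\newcommand{\mm}{\mathbf m}
\newcommand{\sA}{\mathsf A}
\newcommand{\fg}{\mathfrak g}
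\newcommand{\fm}{\mathfrak m}
\newcommand{\Ha}{\mathrm{Ha}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title{Counting Picard rank jumps in ordinary families of K3 surfaces of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be the special fiber, at a prime $p\ge5$ of good reduction, of a GSpin Shimura variety of signature $(b,2)$ with $b\ge3$. Let $Y\subset S$ be a proper, generically ordinary subvariety of dimension $d$ that lies in no special divisor. We prove an asymptotic formula, with positive leading constant, for the number of isolated ordinary points of $Y\cap Z(m_1)\cap\dots\cap Z(m_d)$. The $m_i$ may tend to infinity independently through all locally represented integers prime to $p$, and no monodromy hypothesis is made. For $d=1$ this sharpens the infinitude theorem of Maulik, Shankar and Tang. As an application, we count the fibers in a $d$-parameter family of K3 surfaces that acquire $d$ new divisor classes at once.
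\end{abstract}

\maketitle

\section{Introduction}

\subsection{Families of K3 surfaces}
In a non-isotrivial family of complex K3 surfaces, new divisor classes appear on a dense set of fibers, by a theorem of Green and Oguiso \cite{Og}. Tayou \cite{Tay1} and Tayou--Tholozan \cite{TT} refined this to counting and equidistribution theorems, over curves and over bases of higher dimension.

Over $k=\overline{\bF}_p$, Maulik, Shankar and Tang \cite{MST} proved that a generically ordinary non-isotrivial family over a proper curve has infinitely many Picard rank jumps, provided that $p\geq 5$ does not divide the generic discriminant. Jiang and Shankar \cite{JS} recently showed that the self-intersection of the new class can be prescribed. Both are existence theorems for families with one parameter. A family with $d$ parameters ought to acquire $d$ new classes at isolated points. We prove that it does, with all $d$ self-intersections prescribed, and we count these points.

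Consider a smooth projective family of K3 surfaces $\mathscr X\to Y^\circ$ over an integral $k$-variety of dimension $d\geq1$. We say that it \emph{does not degenerate} if the inertia group of every divisorial valuation of $k(Y^\circ)$ acts on the $\ell$-adic $H^2$ through a finite quotient. This is automatic when $Y^\circ$ is proper. A divisor class on a fiber is \emph{new} if it is orthogonal to the geometric generic Picard lattice. A tuple of classes is \emph{rigid} if its members cannot be deformed together along any curve in the base. A positive integer $m$ is \emph{admissible} if $p\nmid m$ and the generic $\ell$-adic transcendental lattice represents $-2m$ for every $\ell\neq p$.

\begin{theorem}\label{thm_K3}
Let $p\ge5$. Suppose that $\mathscr X\to Y^\circ$ does not degenerate and has generically finite moduli map. Suppose that its geometric generic fiber is ordinary, with Picard lattice of rank $\rho\le17$ and discriminant prime to $p$. Then the following hold for every sufficiently small dense open $U\subset Y^\circ$.
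\begin{enumerate}
\item For all sufficiently large admissible $m_1,\dots,m_d$, some fiber over $U$ carries a rigid tuple of linearly independent new classes $\xi_1,\dots,\xi_d$ with $\xi_i^2=-2m_i$.
\item The number of points of $U(k)$ whose fiber carries such a tuple with $m_1,\dots,m_d\le T$ is $\asymp T^{d(22-\rho)/2}$ as $T\to\infty$.
\end{enumerate}
\end{theorem}

This comes from a more precise result on Shimura varieties. Let $(L,Q)$ be a quadratic $\bZ$-lattice of signature $(b,2)$, self-dual at $p$, and put $n=b+2$. Let $S$ be the fiber over $k$ of the canonical model of the associated GSpin Shimura variety, with Hodge bundle $\omega$ and special divisors $Z(m)$. In terms of the local representation densities $\delta_\ell$, put
\begin{equation}\label{eq_a}
a(m)=\frac{(2\pi)^{n/2}\,m^{b/2}}{\Gamma(n/2)\,|L^\vee/L|^{1/2}}\prod_\ell\delta_\ell(L,m).
\end{equation}
Call $m>0$ admissible if $p\nmid m$ and every $L\otimes\bZ_\ell$ represents $m$. For $b\ge3$ one has $a(m)\ll m^{b/2}$ for all $m$, and $a(m)\asymp m^{b/2}$ for admissible $m$ (see \cite{BK} and \cite[\S7]{MST}).

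Let $U$ be a $d$-dimensional variety mapping to $S$, and let $\mm=(m_1,\dots,m_d)$. The scheme
\[U\times_SZ(m_1)\times_S\dots\times_SZ(m_d)\]
is \'etale locally cut out of $U$ by $d$ equations. Let $N_U(\mm)$ be the number of its isolated points, each weighted by the Hilbert--Samuel multiplicity of these equations. At smooth points of $U$ the weight is the length.

\begin{theorem}\label{thm_main}
Let $b\ge3$ and $p\ge5$. Let $Y$ be an integral projective $k$-variety of dimension $d\ge1$, with a morphism to $S$ that is generically finite onto its image. Assume that the generic point of $Y$ is ordinary and that the image lies in no $Z(m)$. For each $\varepsilon\in\{\pm1\}^d$ there is a constant $c_\varepsilon(Y)$ with
\[0<62^{-d}\,(\omega^d\cdot Y)\le c_\varepsilon(Y)\le(\omega^d\cdot Y)\]
such that, for every nonempty open $U\subset Y$ without supersingular points,
\[N_U(\mm)=\big(c_\varepsilon(Y)+o(1)\big)\,a(m_1)\cdots a(m_d)\]
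as $\min_im_i\to\infty$ through admissible integers with $\big(\frac{m_i}{p}\big)=\varepsilon_i$.
\end{theorem}

There is no averaging, and no condition on the relative sizes of the $m_i$. Since the constant is independent of $U$, a proper closed subset of $Y$ contains a vanishing proportion of the non-supersingular points counted. For $d=1$ the hypotheses are those of \cite[Thm.~1.2]{MST}. The next result counts points without multiplicities.

\begin{theorem}\label{thm_points}
In the setting of Theorem \ref{thm_main}, the number of distinct points of $U(k)$ that contribute to $N_U(\mm)$ for some admissible $m_1,\dots,m_d\le T$ is $\asymp T^{d(b+2)/2}$ as $T\to\infty$.
\end{theorem}

\subsection{Outline of the proof of Theorem \ref{thm_main}}
Suppose that $m_d$ is the largest of the $m_i$. The first $d-1$ divisors cut out curves $\Gamma$ on $Y$. Following \cite{CO} and \cite{MST}, we compute $\Gamma\cdot Z(m_d)$ by Borcherds' modularity theorem. We then subtract the contributions along a divisor $B\subset Y$ containing the non-ordinary locus.

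The new difficulty is that the curves $\Gamma$ move with $\mm$. They meet $B$ in more and more points, with uncontrolled tangency, so estimates at a fixed point of a fixed curve do not suffice. We prove a decay theorem for special endomorphisms which holds along all formal arcs in $Y$ at once and is linear in the order of contact with $B$. The proof has two steps.
\begin{enumerate}
\item At the generic point of $Y$, any $d$ suitably independent special endomorphisms of the $p$-divisible group can be defined only over a perfect field. This uses $p$-adic monodromy.
\item If $d$ such endomorphisms deform very far along an arc, then the coordinate functions of $Y$ are very close to $p$-th powers along it. Comparing two points of the arc rules this out.
\end{enumerate}
The decay theorem shows that the contribution along $B$ is, up to a small uniform error, $a(m_d)$ times the intersection number of $\Gamma$ with a fixed divisor on a blow-up of $Y$. That number is a count of the same kind in dimension $d-1$, and we conclude by induction.

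\subsection{Contributions from supersingular points}
Supersingular points can absorb a positive proportion of the total intersection number, so $c_\varepsilon(Y)$ need not be the degree of $Y$. In Lemma \ref{lem_G} we construct $\bQ$-divisors $G^{\pm}_R$, for $R\geq1$, on blow-ups of $S$ centered in the supersingular locus. They are defined by local densities and do not depend on $Y$. The proof gives
\begin{equation}\label{eq_c}
c_\varepsilon(Y)=\lim_{R_d\to\infty}\cdots\lim_{R_1\to\infty}\ (\omega-G^{\varepsilon_1}_{R_1})\cdots(\omega-G^{\varepsilon_d}_{R_d})\cdot Y,
\end{equation}
where the intersection numbers are computed on strict transforms of $Y$. In particular $c_\varepsilon(Y)=\omega^d\cdot Y$ if $Y$ has no supersingular point. The lower bound for $c_\varepsilon(Y)$ rests on the supersingular estimate of \cite{MST}, recalled as Theorem \ref{thm_MST}.

\subsection{Previous work}
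Tayou \cite{Tay2} extended the theorem of \cite{MST} to non-proper curves. Jiang, Shankar and Yang \cite{JSY} treated non-ordinary curves under a monodromy hypothesis. The closest result to ours is that of Jiang and Shankar \cite{JS}: a generically ordinary curve lying in no special divisor meets $Z(m)$ outside any given finite set, for every large admissible $m$. Applying results on curves repeatedly can produce points on several special divisors, but only when each $m_{i+1}$ is large in terms of the preceding choices.

Proposition \ref{prop_E} is a variant of Jiang's description of monodromy groups \cite{Jiang} and of the algebraicity theorems of \cite{JS}. We include a proof of the integral form that we need. The idea of using this algebraicity to bound an individual local intersection number is due to \cite{JS}. Serre--Tate coordinates over a function field go back to Chai \cite{Chai}. The comparison of scales in \S\ref{sec_app} is modeled on \cite{SSTT}.

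We keep the assumptions of \cite{MST} that $Y$ is proper and $p\ge5$, whereas the existence theorem of \cite{JS} allows non-proper curves and $p=3$. The full analogue of \cite{TT} would also prescribe the products $\xi_i\cdot\xi_j$ for $i\ne j$. We do not prove that.

\subsection{Organization of paper}
Section \ref{sec_GSpin} fixes terminology. The decay results are stated in \S\ref{sec_statements} and proved in \S\S\ref{sec_generic}--\ref{sec_decay}; later sections use only their statements. Theorem \ref{thm_main} is proved in \S\ref{sec_proof}, and Theorems \ref{thm_points} and \ref{thm_K3} in \S\ref{sec_app}.

\subsection*{Notation}
From now on $p\ge5$, $b\ge3$ and $V=L\otimes\bQ$. We write $\Bbbk$ for an arbitrary algebraically closed extension of $k$. The \emph{norm} of a vector $v$ is $Q(v)$, and $r_\Pi(m)$ is the number of vectors of norm $m$ in a definite lattice $\Pi$.

\section{GSpin Shimura varieties and special divisors}\label{sec_GSpin}

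For the facts recalled here see \cite{MP16}, \cite[\S4]{AGHMP} and \cite[\S2]{MST}. The level is hyperspecial at $p$ and small enough for $S$ to be a scheme.

\begin{para}
The smooth variety $S$ carries the Kuga--Satake abelian scheme $\cA$, which defines a finite map to a Siegel moduli space. Put $\pdiv=\cA[p^\infty]$. In each cohomology theory, $\bbH$ denotes the first cohomology of $\cA$, and $\bbL\subset\End(\bbH)$ denotes the realization of $L$. The crystalline realization is a direct summand. The bundle $\omega$ is ample, and the non-ordinary locus is the divisor of the Hasse invariant $\Ha$, a section of $\omega^{p-1}$. Since $V$ is isotropic, no component of $S$ is proper \cite{MP19}.
\end{para}

\begin{para}
For a connected $S$-scheme $\Sigma$, let $L(\Sigma)$ be the group of special endomorphisms of $\cA_\Sigma$, that is, those whose realizations lie in $\bbL$. This condition can be tested at one geometric point. The formula $v\circ v=Q(v)$ makes $L(\Sigma)$ a positive definite integral lattice.

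At a geometric point $x$, the lattice $L_x=L(x)$ has rank at most $n$, and at most $b$ if $x$ is ordinary. If its rank is $n$, then $x$ is supersingular and $L_x\otimes\bZ_\ell\cong L\otimes\bZ_\ell$ for $\ell\ne p$. The deformation locus of $v\in L_x$ is given by one equation $f_v$. The scheme $Z(m)$ of special endomorphisms of norm $m$ is finite and unramified over $S$. It is \'etale locally a Cartier divisor, with normal bundle $\omega^{-1}$ by Grothendieck--Messing theory.
\end{para}

\begin{para}
An \emph{arc} is a morphism $\gamma$ from $\Spec\Bbbk[[t]]$ to $S$, or to a $\Bbbk$-variety over $S$. Its \emph{center} $x$ is the closed point. Given $\gamma$, write
\[L(\nu)=L(\Spec\Bbbk[t]/t^\nu),\qquad M=L(\infty)=\bigcap_\nu L(\nu)=L(\Spec\Bbbk[[t]]).\]
Each $L(\nu)$ with $\nu<\infty$ has $p$-power index in $L(1)=L_x$. Put
\[I_\gamma(m)=\sum_{\nu\ge1}\#\{w\in L(\nu)\setminus M: Q(w)=m\}.\]
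This is the intersection number of $\gamma$ with the branches of $Z(m)$ that do not contain it.
\end{para}

\begin{para}\label{par_ST}
Let $y$ be an ordinary point, and let $\Lambda\cong\bZ_p^b$ be the module of special endomorphisms of $\pdiv_y$. The canonical lift of $y$ is a point of the integral model. The completion of $S$ at $y$ is a formal subtorus of the Serre--Tate torus, with character group $\Lambda$. The character $q(v)$ attached to $v\in\Lambda$ has the deformation locus of $v$ as its kernel, so we may take $f_v=q(v)-1$. See \cite{Noot} and \cite[\S3.5]{MST}.
\end{para}

\begin{para}\label{par_cover}
Let $Y$ be as in Theorem \ref{thm_main}. Let $Y'\to Y$ be a finite surjection of degree $e$ with $Y'$ integral, and let $U'$ be the preimage of $U$. The projection formula for multiplicities gives $eN_U\le N_{U'}$, with equality if the cover is flat over $U$. As $N_U$ increases with $U$, Theorems \ref{thm_main} and \ref{thm_points} for $Y'$ imply them for $Y$. We therefore assume that $Y$ is normal and that all endomorphisms of the geometric generic fiber of $\cA_Y$ are defined over $Y$.
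\end{para}

\section{Lattice decay statements}\label{sec_statements}

Let $K$ be a separable closure of $k(Y)$, and let $\bar K$ be its algebraic closure. Fix a smooth ordinary point $y\in Y(k)$, and embed $K$ in a separable closure of the fraction field of $\widehat\cO_{Y,y}$. This identifies $\Lambda$ with the module of special endomorphisms of $\pdiv_{\bar K}$. Put $\Lambda_\bQ=\Lambda[1/p]$. When $Y$ has real or complex multiplication, some elements of $\Lambda$ never decay. The first statement isolates them.

\begin{proposition}\label{prop_E}
There are a number field $E$ of degree $g$, an order $\cO\subset E$, and an idempotent $\be\in E\otimes\bQ_p$ with $\be(E\otimes\bQ_p)=\bQ_p\be$, which have the following properties.
\begin{enumerate}
\item The ring $\cO$ acts on $\Lambda$, and on $L(\Sigma)$ for all connected $Y$-schemes $\Sigma$. Each $\alpha\in\cO$ acts by a fixed operator $w\mapsto\sum a_iwa_i'$ with $a_i,a'_i\in\End(\cA_Y)$, and $Q(\alpha w)\ll_\alpha Q(w)$ uniformly in $\Sigma$.
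\item An element of $\Lambda$ is defined over $K$ if and only if $\be$ kills it. If $\Lambda^0:=\be\Lambda_\bQ$ has dimension at least $3$, then the image of $\Gal(K/k(Y))$ in $\mathrm{GL}(\Lambda^0)$ contains an open subgroup of $\mathrm{SL}(\Lambda^0)$, or of $\mathrm{SO}(\Lambda^0)$ for a nondegenerate form.
\item One has $g\dim Y<b$. If $Y$ has a supersingular point, then $g(\dim Y+2)\le n$.
\end{enumerate}
\end{proposition}

Fix $c_0\ge 0$ with $p^{c_0}\be\in\cO\otimes\bZ_p$. Our induction runs over the following class of varieties.

\begin{defn}
Let $X$ be an integral projective $\Bbbk$-variety with $1\le\dim X\le\dim Y$, equipped with a $k$-morphism to $Y$ that preserves generic points. Let $K_X\supset K$ be a separable closure of $\Bbbk(X)$. For a subspace $W\subset\Lambda_\bQ$, let $K_X(W)$ be the smallest extension of $K_X$ over which the endomorphisms in $W\cap\Lambda$ are defined. We call $X$ \emph{transversal} if $K_X(W)$ is perfect for every subspace $W\subset\Lambda^0$ of dimension $\dim X$.
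\end{defn}

\begin{theorem}\label{thm_trans}
The variety $Y$ is transversal. If $X$ is transversal and $\dim X\ge2$, then the geometric generic member of any very ample linear system on $X$ is transversal.
\end{theorem}

For an arc in $X$ and $1\le\nu\le\infty$, put $P(\nu)=\{w\in L(\nu)\otimes\bZ_p:\be w=w\}$.

\begin{theorem}[Uniform decay]\label{thm_decay}
Let $X$ be transversal of dimension $d$. There are a constant $C\geq1$ and an effective Cartier divisor $B_0\subset X$, containing the non-ordinary locus, with the following property. Let $B\ge B_0$ be a Cartier divisor, and let $\gamma$ be a nonconstant arc in $X$ with center $x$, not contained in $B$. Put $\beta=\max(\ord_\gamma B,\ord_\gamma\fm_x)$.
\begin{enumerate}
\item Let $\ord_\gamma B<\nu\le\infty$. If $w\in L(\nu)\otimes\bZ_p$ kills $\pdiv[p]$ modulo $t^{1+\ord_\gamma B}$, then $w\in pL(\nu')\otimes\bZ_p$, where $\nu'=\lceil(\nu-\ord_\gamma B)/p\rceil$.
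\item Let $\nu>C\beta$ and $w_1,\dots,w_d\in P(\nu)$. Then some combination $\sum a_iw_i$, with integers $a_i$ not all divisible by $p$, kills $\pdiv[p]$ modulo $t^{1+\beta}$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor_decay}
In this situation, put $C_1=C+2$.
\begin{enumerate}
\item One has $\dim_EM_\bQ\le d-1$.
\item If $\nu>\ord_\gamma B$, then $L(\nu)\cap M_\bQ=M$.
\item If $\dim_EM_\bQ=d-1$ and $\nu\ge C_1p^r\beta$, then $P(\nu)\subset P(\infty)+p^rP(1)$.
\end{enumerate}
\end{corollary}

\begin{proof}
The rank of $P(\infty)$ is $\dim_EM_\bQ$. By Theorem \ref{thm_decay}(1) with $\nu=\infty$, no primitive element of $M\otimes\bZ_p$ kills $\pdiv[p]$ modulo $t^{1+\ord_\gamma B}$. Together with Theorem \ref{thm_decay}(2), this proves (1). If (2) failed, there would be $w\in L(\nu)\setminus M$ with $pw\in M$, and $pw$ would be such a primitive element.

For (3), let $\nu>C\beta$ and $w\in P(\nu)$. Apply Theorem \ref{thm_decay}(2) to $w$ and a basis of $P(\infty)$. By the first paragraph, the coefficient of $w$ is a unit. Theorem \ref{thm_decay}(1) then gives $P(\nu)\subset P(\infty)+pP(\nu')$. Since $\nu'+\beta\ge(\nu+\beta)/p$, we may repeat this $r$ times when $\nu\ge C_1p^r\beta$.
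\end{proof}

If $x\in B$, then $\beta=\ord_\gamma B$. An error proportional to $\beta$, summed over the points where a curve $\Gamma$ meets $B$, is therefore proportional to $B\cdot\Gamma$. This is how the linearity in (3) will be used.

\section{Special endomorphisms at the generic point}\label{sec_generic}

In this section $d=\dim Y$.

\subsection*{Fields of definition}

\begin{para}\label{par_Kummer}
The group $\pdiv_K$ is an extension of a power of $\bQ_p/\bZ_p$ by a power of $\mu_{p^\infty}$. Its extension class is a matrix with entries in $\varprojlim K^\times/K^{\times p^r}$. After completion at $y$, these entries become the Serre--Tate coordinates. Completion is a separable extension, so it creates no new $p^r$-th powers.

By \S\ref{par_ST}, each $q(v)$ is therefore a class in $\varprojlim K^\times/K^{\times p^r}$. The restriction of $v$ to $\pdiv[p^r]$ is defined over a field $F\supset K$ exactly when $q(v)$ is a $p^r$-th power in $F$. Setting $\tilde q(p^{-r}v)=q(v)^{1/p^r}$ gives a homomorphism
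\[\tilde q:\Lambda_\bQ/\Lambda\longrightarrow\bar K^\times/K^\times.\]
For any subset $W\subset\Lambda_\bQ$, write $F(W)$ for the field generated over $F$ by $\tilde q(W)$. This agrees with the earlier notation for subspaces.

We will use the fact that adjoining a line lowers the degree of imperfection $\dim_F\Omega^1_F$ by at most one. Indeed, $F(\bQ_pv)$ is an increasing union of simple extensions $F'$ of $F$, and for each of them the kernel of $F'\otimes\Omega^1_F\to\Omega^1_{F'}$ has dimension at most one.
\end{para}

\begin{para}\label{par_tau}
Let $K\subset F\subset\bar K$, let $\Pi$ be a lattice in a subspace $W\subset\Lambda_\bQ$, and put $F_r=F(p^{-r}\Pi)$. Then $F_{r-1}=F\cdot F_r^p$. So the degrees $[F_r:F_{r-1}]$ are nondecreasing in $r$, and they are at most $p^{\min(\dim W,d)}$. Call their eventual value $p^{\tau_F(W)}$. Then
\[\log_p[F_r:F]=\tau_F(W)\,r+O(1),\]
so $\tau_F(W)$ is independent of $\Pi$. The function $\tau=\tau_K$ is monotone and Galois invariant. The inequality for degrees of composite fields gives
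\begin{equation}\label{eq_submod}
\tau(W+W')+\tau(W\cap W')\le\tau(W)+\tau(W'),\qquad \tau_{K(W')}(W)\le\tau(W+W')-\tau(W').
\end{equation}
One has $\tau_F(W)=0$ if and only if $F(W)=F$. If $\tau(W)=d$ and $\Pi\subset\Lambda$, then $K(p^{-r}\Pi)$ has bounded index in $K^{1/p^r}$, and so $K(W)=\bar K$.

Finally, $\tau(\Lambda_\bQ)=d$. If $Y$ is a subvariety of $S$, this holds because the forms $d\log q(v)$ span $\Omega^1_K$, so that $K(p^{-1}\Lambda)=K^{1/p}$. In general, apply this to the image of $Y$; a finite extension of the base field changes the degrees only by bounded factors.
\end{para}

\subsection*{Monodromy}

\begin{proof}[Proof of Proposition \ref{prop_E}]
Regard $\bbL$ as an overconvergent $F$-isocrystal on the smooth ordinary locus of $Y$. It descends to a finite field and is pure. After a finite cover, its geometric monodromy group is therefore connected and semisimple \cite{DA1}. Let $\fg\subset\mathfrak{so}(\bbL_y)$ be its Lie algebra, a vector space over $K_0=W(k)[1/p]$.

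By \cite[Thm.~1.1.1]{DA2}, the monodromy group of the underlying convergent isocrystal is the stabilizer of the slope filtration in this group. By \cite{Crew}, its image on the unit-root piece $\Lambda\otimes K_0$ is the Zariski closure of the Galois image.

\emph{The Lie algebra.} Write $\bbL_y=K_0z_-\oplus(\Lambda\otimes K_0)\oplus K_0z_+$, where $z_\pm$ has slope $\pm1$ and $(z_-,z_+)=1$. Identify $\wedge^2\bbL_y$ with $\mathfrak{so}(\bbL_y)$ by $(u\wedge u')(v)=(u',v)u-(u,v)u'$. Frobenius normalizes $\fg$, so the slope decomposition gives
\[\fg=(z_-\wedge A)\oplus\fg_0\oplus(z_+\wedge A'),\qquad A,A'\subset\Lambda\otimes K_0.\]
The trace form of $\fg$ is nondegenerate, so $A$ and $A'$ are in perfect duality. The convergent monodromy algebra is $(z_-\wedge A)\oplus\fg_0$. Taking brackets shows that the image of $\fg_0$ in $\mathfrak{so}(\Lambda\otimes K_0)$ preserves $A$ and $A'$ and contains $A\wedge A'$.

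If $a,c\in A$ satisfy $(a,c)\ne0$, then $(a\wedge a')(c)\in A$ forces $a'\in A$ for all $a'\in A'$. The same holds with $A$ and $A'$ exchanged. There are thus two cases.
\begin{itemize}
\item \emph{Orthogonal:} $A=A'$ is nonzero and nondegenerate. Put $N=N_1=K_0z_-+A+K_0z_+$ and $N_2=0$.
\item \emph{Linear:} $A$ and $A'$ are isotropic. Put $N_1=K_0z_-+A'$, $N_2=K_0z_++A$ and $N=N_1\oplus N_2$.
\end{itemize}
The decomposition $\bbL_y=N_1\oplus N_2\oplus N^\perp$ is stable under $\fg$ and Frobenius, so it comes from a decomposition of $\bbL$. Being canonical, it descends to a finite field. Let $\be$ be the projector onto $N_1$. Its kernel on $\Lambda\otimes K_0$ is $A^\perp$, and its image there is $A'$.

\emph{Proof of (2).} The slope zero part of $\ker\be$ is the first step of its slope filtration, so it is a unit-root subobject of $\bbL$. It is constant over $\widehat\cO_{Y,y}$. By full faithfulness of the Dieudonn\'e functor \cite{dJ1}, a multiple of any $v\in\Lambda\cap\ker\be$ deforms over this ring. Hence $q(v)=1$, and $v$ is defined over $K$.

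Conversely, let $\Lambda'\subset\Lambda$ be the Galois submodule of elements defined over $K$. The evaluation map $\Lambda'\otimes\pdiv\to\pdiv$ descends to $k(Y)$, and extends over the smooth ordinary locus by normality. It gives a convergent subisocrystal of $\bbL$ with fiber $\Lambda'\otimes K_0$. This fiber is stable under $z_-\wedge A$, so $\Lambda'\subset A^\perp$.

On $A'=\Lambda^0\otimes K_0$, the space $A\wedge A'$ acts as $\mathfrak{so}(A')$ or $\mathfrak{gl}(A')$. The Lie algebra of a $p$-adic linear group contains the derived algebra of its algebraic envelope, and (2) follows. We also obtain $d=\tau(\Lambda^0)\le\dim\Lambda^0$.

\emph{Proof of (1).} The ring $\cR=\End(\cA_Y)\otimes\End(\cA_Y)^{\rm op}$ acts on $\End(\bbH)$. We claim that $\be$ is induced by an element of $\cR\otimes\bQ_p$. By de Jong's theorem \cite[Thm.~2.6]{dJ2}, every endomorphism of the $F$-isocrystal $\bbH$ that is defined on a finite cover over a finite field lies in $\End(\cA_Y)\otimes\bQ_p$.

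Clifford multiplication embeds $\wedge^*\bbL$ in $\End(\bbH)$. The line $\det N$ is trivial on a cover of degree at most two, and conjugation by its generator acts on $N$ and $N^\perp$ by opposite signs. This gives the projector onto $N$. In the linear case, the operator acting by $1,-1,0$ on $N_1,N_2,N^\perp$ lies in $\mathfrak{so}(\bbL)$, so it is the commutator with a section of $\wedge^2\bbL$. The claim follows.

Take the canonical lift of $y$ and embed $W(k)$ in $\bC$. Then $\cR$ acts on the rational Betti realization of $\End(\bbH)$, which contains $V$. Let $\cR'$ be the stabilizer of $V$, let $\cO$ be its image in $\End(V)$, and put $E=\cO\otimes\bQ$. By the comparison isomorphisms and the connectedness of $Y$, the ring $\cR'$ preserves each realization of $\bbL$ on $Y$ and acts on it through $\cO$. So $\cO$ acts on special endomorphisms. Comparison also shows that $\cR'\otimes\bQ_p$ is the full stabilizer of the crystalline $\bbL$ in $\cR\otimes\bQ_p$. Hence $\be\in E\otimes\bQ_p$.

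The Rosati norm is submultiplicative, constant in families, and proportional to $Q^{1/2}$ on special endomorphisms. This gives $Q(\alpha w)\ll_\alpha Q(w)$.

The algebra $E$ acts on the slope $-1$ line by a character $\chi:E\to\bQ_p$. Suppose $\chi(\alpha)=0$. At the canonical lift of any smooth ordinary point, $\alpha V$ is a rational Hodge structure with no part of type $(-1,1)$. It is therefore spanned by special endomorphisms. So all Frobenius elements act on the $\ell$-adic sheaf $\alpha\bbL$ with bounded finite order, and by Chebotarev's theorem its monodromy is finite. By Zarhin's theorem \cite{Zar}, a nonzero element of $\alpha V\subset L_y\otimes\bQ$ would extend to a finite cover of $Y$. As $Y$ lies in no special divisor, $\alpha=0$.

Thus $E$ is a field embedded in $\bQ_p$. Since $z_-$ generates the $\fg$-module $N_1$, the field $E$ acts on $N_1$ through $\chi$. This shows that $\be(E\otimes\bQ_p)=\bQ_p\be$.

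\emph{Proof of (3).} We have $\dim N_1=n/g$. In the orthogonal case $d\le n/g-2$. So $gd<b$ unless $g=1$ and $d=b$, which is impossible because $S$ has no proper component. In the linear case $g\ge2$ and $d\le n/g-1$. Here the determinant of $\be\bbL$ has slope $-1$ at every point, so $Y$ has no supersingular point. It remains to exclude $g=2$ and $d=b/2$.

In that case $E$ acts on the Hodge structure of the canonical lift of the point $\Spec\bar K$, through different embeddings on the parts of type $(1,-1)$ and $(-1,1)$. So $E$ is imaginary quadratic and split at $p$, and $V$ is Hermitian of signature $(d,1)$. Consider the Shimura variety of Hodge type attached to the preimage of $\mathrm U(V)$ in $\mathrm{GSpin}(V)$, with hyperspecial level at $p$. The canonical lift is isogenous to the abelian variety at one of its points. By good reduction, that point specializes to a point $z$ of the $d$-dimensional special fiber.

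Isogenous ordinary abelian varieties can be defined over the same algebraically closed fields. Hence $z$ has transcendence degree $d$, so it is a generic point. Since $d\ge2$, the Hermitian space is isotropic. The abelian scheme therefore degenerates at the boundary of every component of this special fiber \cite{MP19}. This contradicts the properness of $Y$.
\end{proof}

\subsection*{Transversality}

\begin{proof}[Proof of Theorem \ref{thm_trans}]
We first show that $\tau(W)=\dim W$ for all $W\subset\Lambda^0$ of dimension at most $d$. By \S\ref{par_tau}, this implies that $Y$ is transversal.

Suppose not, and let $W$ be a counterexample of minimal dimension $s$. Then $\tau(W)=s-1$, and $s\ge2$ by Proposition \ref{prop_E}(2). By \eqref{eq_submod} there is a largest subspace $\Phi\subset\Lambda^0$ containing $W$ with $\tau(\Phi)=s-1$. It is proper, so $\dim\Lambda^0\ge3$. If a Galois element $\sigma$ moves $\Phi$, then
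\begin{equation}\label{eq_flat}
\dim(\Phi\cap\sigma\Phi)\le s-2\le\dim\Phi-2.
\end{equation}
Indeed, otherwise $\tau(\Phi\cap\sigma\Phi)=s-1$, and \eqref{eq_submod} would give $\tau(\Phi+\sigma\Phi)=s-1$.

In the case of $\mathrm{SL}$, a suitable small transvection contradicts \eqref{eq_flat}. In the case of $\mathrm{SO}$, suppose that there is $a\in\Phi^\perp\setminus\Phi$, and choose $c\notin\Phi^\perp$. For small $t\neq0$, the element $\exp(t\,a\wedge c)$ moves $\Phi$ and fixes its hyperplane $\Phi\cap c^\perp$. This again contradicts \eqref{eq_flat}. If $\Phi\not\subset\Phi^\perp$, apply the same construction to $\Phi^\perp$ and take orthogonal complements. We are left with the case $\Phi=\Phi^\perp$.

Choose a plane $W_0\subset\Phi$ and an isotropic plane $\langle a,c\rangle$ dual to it. For small $t\neq0$ put
\[\sigma_\pm=\exp(\pm t\,a\wedge c),\qquad W_\pm=\sigma_\pm W_0,\qquad \Phi'=\Phi\cap\langle a,c\rangle^\perp.\]
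Then $\sigma_\pm\Phi=\Phi'\oplus W_\pm$, and $\dim\Phi'=s-2$ by \eqref{eq_flat}. The isomorphism $\phi=\sigma_-\sigma_+^{-1}:W_+\to W_-$ satisfies $v+\phi v\in W_0$. For nonzero $v_\pm\in W_\pm$, the spaces $\Phi'+\bQ_pv_\pm$ and $\sigma_\pm\Phi$ have the same value of $\tau$. By \eqref{eq_submod} and maximality,
\[\tau(\Phi'+\bQ_pv_++\bQ_pv_-)=\tau(\Phi'+W_++W_-)=s.\]
Enlarge $\Phi'$ by $d-s$ vectors to a space $\Phi''$ of dimension $d-2$ with $\tau(\Phi''+W_++W_-)=d$. Put $K'=K(\Phi'')$. Then $K'(\bQ_pv_++\bQ_pv_-)=\bar K$ for all nonzero $v_\pm$. By \S\ref{par_Kummer}, the field $K'$ has degree of imperfection $2$, and $K'(\bQ_pv_+)\ne K'$. By \eqref{eq_submod}, $\tau_{K'}\le1$ on each of $W_0$, $W_+$ and $W_-$.

It follows that $\Pi=\{v\in W_+:K'(\{v\})=K'\}$ is a lattice in $W_+$. For large $r$, the field $F=K'(p^{-r}(\Pi+\phi\Pi))$ contains $K'^{1/p}$. The forms
\[\eta(v)=d\log\tilde q(p^{-r}v),\qquad v\in\Pi+\phi\Pi,\]
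are then well defined and additive in $v$, and they span the plane $\Omega^1_F$. Since $\tau_{K'}\le1$ on the three planes, each of $\eta(\Pi)$, $\eta(\phi\Pi)$ and $\eta((1+\phi)\Pi)$ spans at most a line. So the first two span complementary lines. If $v\in\Pi$ is primitive, then by \S\ref{par_tau}
\[[K'(\{p^{-r}v\}):K']=p^r\ge[K'(p^{-r}\Pi):K'].\]
These two fields are therefore equal, and so $\eta(v)\ne0$.

Let $v,v'$ be a basis of $\Pi$. As $\eta((1+\phi)\Pi)$ spans a line, there is a single $u\in F$ with
\[\eta(v')=u\,\eta(v),\qquad\eta(\phi v')=u\,\eta(\phi v).\]
All four forms are closed. So $du$ lies in both complementary lines, and $u$ is a $p$-th power. The Cartier operator fixes logarithmic forms, so $u^{1/p}=u$ and $u\in\bF_p$. Then $\eta$ kills a primitive vector of $\Pi$, a contradiction. Thus $Y$ is transversal.

\emph{Hyperplane sections.} Let $X$ be transversal, and let $u_1,\dots,u_N$ be affine coordinates for the given embedding. The generic section $X_1=\{\sum a_iu_i=a_0\}$ is defined over $\overline{\Bbbk(a_0,\dots,a_N)}$, and it is integral by Bertini's theorem. Its function field is algebraic over the purely transcendental extension $\Bbbk(X)(a_1,\dots,a_N)$.

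Let $W\subset\Lambda^0$ have dimension $\dim X-1$, and put $F=K_X(W)$. Adjoining one more line makes $F$ perfect, so $[F:F^p]\le p$. The field $F_1=F(a_1^{1/p^\infty},\dots,a_N^{1/p^\infty})$ has the same degree of imperfection. If $F$ is imperfect, then $u_i\notin F^{p^j}$ for some $i$ and $j$, and hence $a_0\notin F_1^{p^j}$. Some $p$-power root of $a_0$ is then a $p$-basis of $F_1$. In either case $F_1(a_0^{1/p^\infty})$ is perfect, and so is its algebraic extension $K_{X_1}(W)$.
\end{proof}

\section{Decay along arcs}\label{sec_decay}

We prove Theorem \ref{thm_decay}; now $d=\dim X$. Cover $X$ by finitely many affine open sets $\Spec\sA$. On each we will find a nonzero $h\in\sA$, vanishing on the non-ordinary locus, such that both assertions hold whenever $\ord_\gamma h\le\ord_\gamma B$. We then take $B_0$ to contain all the subschemes $\{h=0\}$. We may replace $h$ by a nonzero multiple finitely many times.

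\subsection*{Division by $p$}

\begin{proof}[Proof of Theorem \ref{thm_decay}(1)]
The endomorphisms of $\pdiv[p]$ form an affine $\sA$-scheme of finite type. Let $J$ be the ideal of its zero section, and let $J^{[p]}$ be generated by the $p$-th powers of elements of $J$. Over the ordinary locus, the endomorphisms inducing zero on the \'etale and multiplicative parts form an open and closed subgroup. It is \'etale locally a power of $\mu_p$. On this subgroup $J^{[p]}=0$, and away from it $J$ is the unit ideal. So $J^{[p]}=J\cdot J^{[p]}$ over the ordinary locus, and we may choose $h$ with
\[hJ^{[p]}\subset J\cdot J^{[p]}.\]

Suppose first that $\nu<\infty$. At the $\Bbbk[t]/t^\nu$-point given by $w$, the ideal $J$ becomes $(t^j)$ with $\ord_\gamma h<j\le\nu$. The inclusion gives $\ord_\gamma h+pj\ge\min((p+1)j,\nu)$. Hence $\ord_\gamma h+pj\ge\nu$, and $w$ kills $\pdiv[p]$ modulo $t^{\nu'}$. If $\nu=\infty$, applying this to all finite $\nu$ shows that $w$ kills $\pdiv[p]$ over $\Bbbk[[t]]$.

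Write $w=w_0+pw_1$ with $w_0\in L(\nu)$ and $w_1\in L(\nu)\otimes\bZ_p$. Then $w_0$ kills $\cA[p]$ modulo $t^{\nu'}$. So $w_0/p$ is an endomorphism there, and it is special.
\end{proof}

\subsection*{Preliminary lemmas}
The $d$-tuples in $\Lambda\cap\Lambda^0$ that are independent modulo $p$ form a compact set. By transversality, each such tuple satisfies
\begin{equation}\label{eq_root}
K_X^{1/p}\subset K_X(\{p^{-r}v_1,\dots,p^{-r}v_d\})
\end{equation}
for large $r$. This condition depends only on the tuple modulo $p^r$. We may therefore fix one $r\geq 1$ that works for all tuples.

Put $r'=r+c_0$. By Proposition \ref{prop_E}(1), $p^{c_0}\be$ is given by an operator $\xi:w\mapsto\sum a_iwa_i'$ with coefficients in $\End(\cA_Y)\otimes\bZ_p$. This operator acts on all endomorphisms of $\pdiv[p^{r'}]$. An endomorphism $w$ of $\pdiv[p^{r'}]$ over an $\sA$-algebra $\sA'$ acts on the crystal $\bbH/p^{r'}$ \cite{BBM}, and so on $\bbH(W_{r'}(\sA'))$. Let $\cE$ be the scheme of those $w$ for which this action lies in $\bbL(W_{r'}(\sA'))$ and $\xi(w)=p^{c_0}w$.

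These are closed conditions, so $\cE$ is affine of finite type over $\sA$. Every element of $P(\nu)$ gives a $\Bbbk[t]/t^\nu$-point of $\cE$. Let $\cE^d$ be the $d$-fold fiber power over $\sA$, and fix generators $u_1,\dots,u_N$ of the $\Bbbk$-algebra $\sA$.

\begin{lemma}\label{lem_comp}
One can choose $h$ so that every reduced irreducible component $\cW$ of $\cE^d$ satisfies one of the following:
\begin{enumerate}
\item[(a)] $h$ vanishes on $\cW$;
\item[(b)] every $h^pu_i$ is a $p$-th power in $\cO(\cW)$;
\item[(c)] a nontrivial $\bF_p$-combination of the $d$ universal endomorphisms kills $\pdiv[p]$ over $\cW$.
\end{enumerate}
\end{lemma}

\begin{proof}
Arrange (a) for the components that do not dominate $X$. The generic fiber of $\cE$ is finite. So any other component has function field $F$ finite over $\Bbbk(X)$; embed $F$ in $\bar K_X$.

Over $\bar K_X$ the group $\pdiv$ splits, and its truncated endomorphisms lift. By the first condition defining $\cE$, each universal endomorphism comes from some $v\in\Lambda$. By the second, $(1-\be)v\in p^r\Lambda$. So the restrictions to $\pdiv[p^r]$ come from elements $v_1,\dots,v_d$ of $\Lambda\cap\Lambda^0$.

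If these are dependent modulo $p$, then (c) holds, because $\cW$ is reduced. Otherwise \eqref{eq_root} gives $K_X^{1/p}\subset K_XF$. As $K_XF/F$ is separable, $u_i^{1/p}\in F$. Clearing denominators gives (b).
\end{proof}

In the next lemma it matters that the $z_i$ are functions on $X$, and not just power series in $t$.

\begin{lemma}\label{lem_power}
Let $\gamma$ be a nonconstant arc in $\Spec\sA$ with $\ord_\gamma h\le\beta$ and $\ord_\gamma\fm_x\le\beta$. Suppose that there are $z_i\in\sA$ with $\ord_\gamma(h^pu_i-z_i^p)\ge\nu$ for all $i$. Then $\nu\le(p+2)\beta$.
\end{lemma}

\begin{proof}
Regard elements of $\sA$ as power series in $t$, and put $\Delta f=f(t+s)-f(t)\in\Bbbk[[t,s]]$. For real $\lambda\ge1$, let $v_\lambda$ be the monomial valuation with $v_\lambda(t)=1$ and $v_\lambda(s)=\lambda$. Put $\psi(\lambda)=\min_iv_\lambda(\Delta u_i)$. Since the $u_i$ generate $\sA$, we have $v_\lambda(\Delta f)\ge\psi(\lambda)$ for every $f\in\sA$.

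The function $\psi$ is finite and continuous, with $\psi(\lambda)\ge\lambda$ and $\psi(1)=\ord_\gamma\fm_x\le\beta$. Choose $\lambda$ with $\psi(\lambda)=2\beta$, and choose $i$ attaining the minimum. In the identity
\[h(t)^p\,\Delta u_i=(\Delta z_i)^p-u_i(t+s)(\Delta h)^p+\Delta(h^pu_i-z_i^p),\]
the left side has valuation at most $(p+2)\beta$. The right side has valuation at least $\min(2p\beta,\nu)$. As $2p>p+2$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_decay}(2)]
Some product of $C_0$ minimal primes of $\cO(\cE^d)$, with repetitions allowed, is zero. Put $C=C_0(p+2)$. We may assume that $C\beta<\nu<\infty$.

The $w_i$ define a homomorphism $\cO(\cE^d)\to\Bbbk[t]/t^\nu$. Its image is the image $\sA'$ of $\sA$. Indeed, the deformation locus of an endomorphism of $\cA_x$ is a closed subscheme of $\Spec\sA'$, and $\sA'\to\Bbbk[t]/t^\nu$ is injective. So every element of $L(\nu)$ is already defined over $\sA'$.

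One of the minimal primes maps into $(t^{\nu_1})$, where $\nu_1=\lceil\nu/C_0\rceil>(p+2)\beta$. Modulo $t^{\nu_1}$, our point therefore lies on a reduced component $\cW$, and the image of $\cO(\cW)$ is the image of $\sA$. Case (a) of Lemma \ref{lem_comp} would give $\nu_1\le\beta$. Case (b) is excluded by Lemma \ref{lem_power}. So (c) holds, which proves the assertion.
\end{proof}

\section{Proof of Theorem \ref{thm_main}}\label{sec_proof}

\subsection*{Representation numbers}
Let $\cP$ be the set of isometry classes of positive definite integral lattices $\Pi$ of rank $n$ with $\Pi\otimes\bZ_\ell\cong L\otimes\bZ_\ell$ for all $\ell\ne p$. For $\Pi\in\cP$ and $p\nmid m$, put
\[D(\Pi)=\frac{|\Pi^\vee/\Pi|^{1/2}}{|L^\vee/L|^{1/2}},\qquad \kappa_\varepsilon(\Pi)=\frac{\delta_p(\Pi,m)}{D(\Pi)\,\delta_p(L,m)},\qquad\varepsilon=\Big(\frac mp\Big).\]
Here $D(\Pi)$ is a power of $p$, and the rational number $\kappa_\varepsilon(\Pi)$ depends on $m$ only through $\varepsilon$. Counting solutions modulo $p$ gives $\kappa_\varepsilon(\Pi)\le4/D(\Pi)$. By Siegel's formula and \eqref{eq_a}, the weighted average of the representation numbers of $m$ over the genus of $\Pi$ is $\kappa_\varepsilon(\Pi)a(m)$.

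Call a lattice \emph{$m$-spanned} if its vectors of norm $O(m)$ span it over $\bQ$. The implied constant is fixed and will depend only on $Y$.

\begin{lemma}\label{lem_count}
Let $\Pi$ be a positive definite integral lattice of rank $s\le n$ and covolume $\Delta$, and let $\eta>0$. The following estimates are uniform in $\Pi$.
\begin{enumerate}
\item If $\Pi$ is $m$-spanned, then $\Delta\ll m^{s/2}$ and $\#\{v\in\Pi:Q(v)\le m\}\asymp m^{s/2}/\Delta$. If also $s\ge2$, then $r_\Pi(m)\ll_\eta m^\eta(m^{s/2}/\Delta)^{1-2/s}$.
\item If $s<n$, or if $\Pi$ is not $m$-spanned, then $r_\Pi(m)\ll_\eta m^{(b-1)/2+\eta}$.
\item If $\Pi\in\cP$ and $p\nmid m$, then $r_\Pi(m)=\kappa_\varepsilon(\Pi)a(m)+O(D(\Pi)^nm^{n/4})$. If moreover $\Pi$ is $m$-spanned, then $r_\Pi(m)\ll m^{b/2}D(\Pi)^{-1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take a reduced basis, with lengths $\lambda_1\le\dots\le\lambda_s\ll\sqrt m$ and $\prod\lambda_i\asymp\Delta$. A vector of norm at most $m$ has coordinates $x_i\ll\sqrt m/\lambda_i$, and a comparable box lies inside this ball. This gives the first two claims. Once $x_3,\dots,x_s$ are fixed, the equation $Q=m$ is an ellipse with integer coefficients of size $m^{O(1)}$. It has $O(m^\eta)$ integral points by the divisor bound. Finally, $\prod_{i\ge3}(\sqrt m/\lambda_i)\ll(m^{s/2}/\Delta)^{1-2/s}$.

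(2) Apply (1) to the sublattice generated by the vectors of norm $m$.

(3) Put $D=D(\Pi)$, and let $\Pi'$ lie in the genus of $\Pi$. The difference $F$ of their vector-valued theta series is a cusp form of weight $n/2$ for a unitary representation. So $(\operatorname{Im}z)^{n/4}\|F(z)\|$ is invariant under $\mathrm{SL}_2(\bZ)$. Nonzero vectors of the dual lattices have norm $\gg D^{-2}$, so a packing argument bounds this function by $O(D^n)$ on the standard fundamental domain. Hence $r_\Pi(m)-r_{\Pi'}(m)\ll D^nm^{n/4}$. Averaging over $\Pi'$ gives the first claim.

Since $n/4\le b/2-1/4$, the second claim follows when $D^{n+1}\le m^{1/4}$. Otherwise use (1), with $1-2/n\ge3/5$ and $\eta=1/(40(n+1))$.
\end{proof}

\subsection*{The global intersection number}
For a closed point $x$ of a smooth curve over $S$, write $I_x$ for $I_\gamma$, where $\gamma$ is the completion of the curve at $x$.

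\begin{lemma}\label{lem_global}
Let $X$ be a projective $\Bbbk$-variety over $S$, with an ample divisor $B$. Let $\Gamma$ be a smooth projective connected curve with a nonconstant map to $X$ and with non-supersingular generic point. Then, uniformly in $\Gamma$ and $m\ge1$,
\[\sum_{x\in\Gamma}I_x(m)=a(m)\,(\omega\cdot\Gamma)+O\big(m^{b/2-1/4}\,(B\cdot\Gamma)\big).\]
\end{lemma}

\begin{proof}
By \cite{Bor,HMP}, the series $-\omega+\sum Z(m)q^m$ is a component of a modular form of weight $n/2$ with values in a finite-dimensional subspace of $\Pic(S)_\bQ$. Its Eisenstein part has $m$-th coefficient $a(m)\omega$ \cite{BK}. So $Z(m)-a(m)\omega$ is a combination of finitely many fixed classes, with coefficients $O(m^{n/4})$. Each fixed class has degree $O(B\cdot\Gamma)$ on $\Gamma$.

Let $M$ be the lattice at the geometric generic point of $\Gamma$. The branches of $Z(m)$ containing $\Gamma$ contribute their normal bundles, so
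\[Z(m)\cdot\Gamma=\sum_xI_x(m)-r_M(m)(\omega\cdot\Gamma).\]
Now apply Lemma \ref{lem_count}(2) to $M$.
\end{proof}

\subsection*{The supersingular divisors}

\begin{theorem}[Maulik--Shankar--Tang]\label{thm_MST}
Let $\gamma$ be an arc over $k$ with ordinary generic point, whose center $x$ has $L_x\in\cP$. Then for $\varepsilon=\pm1$,
\[\sum_{\nu\ge1}\kappa_\varepsilon(L(\nu))\le\frac{61}{62}\cdot\frac{\ord_\gamma\Ha}{p-1}.\]
\end{theorem}

This is the inequality established in the proof of \cite[Prop.~7.17]{MST}, from the decay theorems for formal curves in \cite[\S\S5--6]{MST}. It involves only the lattices $L(\nu)\otimes\bZ_p$, so the assumption made there that $L$ is maximal plays no role.

\begin{lemma}\label{lem_G}
For each $R\ge1$ there is a projective birational map $S_R\to S$ from a normal variety, which is an isomorphism outside the supersingular locus, with $\bQ$-Cartier divisors $G_R^\pm$ on $S_R$ such that
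\[\ord_\gamma G^\varepsilon_R=\sum_{\substack{\nu:\ L(\nu)\in\cP\\ D(L(\nu))<p^{3R}}}\kappa_\varepsilon(L(\nu))\]
for every generically ordinary arc $\gamma$. Every generically ordinary smooth projective curve $\Gamma$ over $\Bbbk$ satisfies $0\le G_R^\varepsilon\cdot\Gamma\le\frac{61}{62}\,\omega\cdot\Gamma$.
\end{lemma}

\begin{proof}
Let $\cP_R$ be the finite set of $\Pi\in\cP$ with $D(\Pi)<p^{3R}$. For $\Pi\in\cP_R$, the isometric embeddings of $\Pi$ into the lattice of special endomorphisms form a finite unramified $S$-scheme. It lies over the supersingular locus. Let $\mathcal I_\Pi$ be the zeroth Fitting ideal of the direct image of its structure sheaf. Fitting ideals commute with base change, so
\[\ord_\gamma\mathcal I_\Pi=\sum_\nu\#\Emb(\Pi,L(\nu)).\]
If $\Pi$ embeds in $L(\nu)$, then $L(\nu)\in\cP_R$. When $\cP_R$ is ordered by $D$, the matrix $(\#\Emb(\Pi,\Pi'))$ is triangular with nonzero diagonal. So the sum in the statement is a fixed rational combination of the numbers $\ord_\gamma\mathcal I_\Pi$. Let $S_R$ be the normalized blow-up of $\prod\mathcal I_\Pi$, and let $G_R^\varepsilon$ be the corresponding combination of exceptional divisors.

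Both $G_R^\varepsilon$ and $\frac{61}{62(p-1)}\operatorname{div}(\Ha)-G_R^\varepsilon$ have nonnegative order on all generically ordinary arcs over $k$, the latter by Theorem \ref{thm_MST}. They are therefore effective, which gives the last assertion.
\end{proof}

\subsection*{Local intersection numbers}
Let $X$ be transversal of dimension $d$, and let $B\geq B_0$ be as in Theorem \ref{thm_decay}.

\begin{proposition}\label{prop_local}
Let $m$ be admissible, with $(\frac mp)=\varepsilon$. Let $\gamma$ be an arc centered in $B$ but not contained in it. Suppose that $M$ contains an $E$-basis of $M_\bQ$ consisting of $d-1$ vectors of norm at most $2m$. Then, uniformly in $\gamma$,
\[I_\gamma(m)=a(m)\ord_\gamma G_R^\varepsilon+(\ord_\gamma B)\,m^{b/2}\big(O(p^{-R/2})+O_R(m^{-1/4})\big).\]
\end{proposition}

\begin{proof}
Here $\beta=\ord_\gamma B$. We split the sum defining $I_\gamma(m)$ at $\nu=C_1p^R\beta$.

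\emph{Large $\nu$.} Let $C_1p^r\beta\le\nu<C_1p^{r+1}\beta$ with $r\ge R$, and suppose that $L(\nu)\setminus M$ has a vector of norm $m$. Let $V'$ be the $E$-span of $M$ and all such vectors. By Corollary \ref{cor_decay}(2), $\dim_EV'=d-1+j$ with $j\ge1$. The lattice $\Pi=L(\nu)\cap V'$ has rank $s=g(d-1+j)$, and it is $m$-spanned by Proposition \ref{prop_E}(1).

The module $P'=P(1)\cap(V'\otimes\bQ_p)$ has rank $d-1+j$. By Corollary \ref{cor_decay}(3), its intersection with $\Pi\otimes\bZ_p$ lies in $P(\infty)+p^rP'$. So $\Pi$ has index at least $p^{rj}$ in the integral lattice $L_x\cap V'$, and its covolume is $\gg p^{rj}$. By Lemma \ref{lem_count}(1), $p^r\ll m^{s/2j}$. In particular only $O(\log 2m)$ values of $r$ occur.

Suppose $s<n$. For $s\ge2$, Lemma \ref{lem_count}(1) bounds $p^rr_\Pi(m)$ by a monomial in $p^r$. Evaluating it at the two ends of the range $1\le p^r\ll m^{s/2j}$ gives
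\[p^r\,r_\Pi(m)\ll m^\eta\max(m^{s/2-1},m^{s/2j})\le m^{(b-1)/2+\eta},\]
because $s/j\le gd\le b-1$ by Proposition \ref{prop_E}(3). The same bound is clear for $s=1$.

Suppose $s=n$. Then $x$ is supersingular, so $j=n/g-d+1\ge3$. Lemma \ref{lem_count}(3) gives $p^rr_\Pi(m)\ll m^{b/2}p^{-r/2}$.

There are $O(p^r\beta)$ values of $\nu$ for each $r$. The large $\nu$ therefore contribute $O(\beta m^{b/2}(p^{-R/2}+m^{-1/4}))$. The same index computation with $V'=L_x\otimes\bQ$ shows that $D(L(\nu))\ge p^{3R}$ whenever $L(\nu)\in\cP$. So these $\nu$ do not contribute to $\ord_\gamma G_R^\varepsilon$.

\emph{Small $\nu$.} There are $O(p^R\beta)$ remaining terms $r_{L(\nu)}(m)-r_M(m)$. We apply Lemma \ref{lem_count}(2) and (3). First, $r_M(m)\ll m^{b/2-1/4}$. If $L(\nu)\in\cP_R$, then
\[r_{L(\nu)}(m)=\kappa_\varepsilon(L(\nu))a(m)+O_R(m^{b/2-1/4}).\]
Otherwise $r_{L(\nu)}(m)\ll m^{b/2}(p^{-3R/2}+m^{-1/4})$. Summing these estimates proves the proposition.
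\end{proof}

\begin{lemma}\label{lem_isolated}
Let $x\in X\setminus B$ and $v_1,\dots,v_i\in L_x$, and let $Z\subset\Spec\widehat\cO_{X,x}$ be their common deformation locus. If the vectors are dependent over $E$, then all components of $Z$ have dimension greater than $d-i$. If they are independent over $E$ and $i=d$, then $\dim Z=0$.
\end{lemma}

\begin{proof}
If $v_i$ is in the $E$-span of the others, then a multiple of $v_i$ deforms wherever they do. By \S\ref{par_ST}, a power of $f_{v_i}$ lies in the ideal of the other $i-1$ equations. This proves the first claim. If $\dim Z>0$, then $Z$ contains a nonconstant arc. So the second claim follows from Corollary \ref{cor_decay}(1).
\end{proof}

\subsection*{The induction}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Write $a(\mm)=\prod a(m_i)$. We prove the following by induction on $d$, for every transversal $X$ of dimension $d$ over any $\Bbbk$ and every nonempty open $U\subset X$ without supersingular points. The iterated limit $c_\varepsilon(X)$ in \eqref{eq_c} exists and lies between $62^{-d}(\omega^d\cdot X)$ and $\omega^d\cdot X$. The ratio $N_U(\mm)/a(\mm)$ tends to it. Moreover,
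\begin{equation}\label{eq_upper}
N_U(\mm)\ll(m_1\cdots m_d)^{b/2}\qquad\text{for all positive integers }m_i.
\end{equation}
By Theorem \ref{thm_trans} this suffices.

\emph{Step 1: the curves.} Put $\mm'=(m_1,\dots,m_{d-1})$ and $m=m_d$. Let $\Gamma$ run over the smooth projective models of the one-dimensional irreducible components of $U\times_SZ(m_1)\times_S\dots\times_SZ(m_{d-1})$. Let $\mu_\Gamma$ be the Hilbert--Samuel multiplicity of the $d-1$ equations along the component, and put $\cC_U=\sum\mu_\Gamma\Gamma$. For $d=1$ this is the normalization of $X$.

Let $X'\to X$ be projective and birational, and an isomorphism over $U$. Then $X'$ is transversal, and each $\Gamma$ maps to it. Suppose $d\ge2$, and let $H$ be the geometric generic member of a very ample system on $X'$. It meets the one-dimensional components only at their generic points, and it meets the other components in positive dimension. The associativity formula for multiplicities gives
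\[H\cdot\cC_U=N_{U\cap H}(\mm').\]
By Theorem \ref{thm_trans}, the inductive hypothesis applies to $H$. By linearity, every $\bQ$-Cartier divisor $H$ on $X'$ satisfies
\begin{equation}\label{eq_lambda}
\frac{H\cdot\cC_U}{a(\mm')}\longrightarrow\lambda(H):=\lim_{R_{d-1}}\cdots\lim_{R_1}\ (\omega-G_{R_1}^{\varepsilon_1})\cdots(\omega-G_{R_{d-1}}^{\varepsilon_{d-1}})\cdot H.
\end{equation}
The limit is independent of $U$. Approximating the nef class $\omega$ by ample classes gives
\begin{equation}\label{eq_omega}
62^{1-d}(\omega^d\cdot X)\le\lambda(\omega)\le\omega^d\cdot X.
\end{equation}
For $d=1$ these statements hold with $\lambda=\deg$.

\emph{Step 2: the last divisor.} Let $(x,v_1,\dots,v_d)$ be an isolated point. All components through $(x,v_1,\dots,v_{d-1})$ are then curves, and $v_d$ deforms along none of their branches. The multiplicity of the point is the sum of $\mu_\Gamma\ord f_{v_d}$ over these branches. Hence
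\begin{equation}\label{eq_N}
N_U(\mm)\le\sum_\Gamma\mu_\Gamma\sum_{x\in\Gamma\text{ over }U}I_x(m).
\end{equation}
With Lemma \ref{lem_global} and the inductive hypothesis, this proves \eqref{eq_upper}.

Choose an ample divisor $B\ge B_0$ containing $X\setminus U$, and put $U_0=X\setminus B$. Let $\Gamma$ occur in $\cC_{U_0}$. By Lemma \ref{lem_isolated} and Corollary \ref{cor_decay}(1), its vectors $v_1,\dots,v_{d-1}$ form an $E$-basis of $M_\bQ$. If $x\in\Gamma$ lies over $U_0$ and $v_d\in L_x\setminus M$, then $v_d\notin M_\bQ$ by Corollary \ref{cor_decay}(2). So $(x,v_1,\dots,v_d)$ is isolated by Lemma \ref{lem_isolated}. Thus \eqref{eq_N} is an equality for $U_0$.

\emph{Step 3: the limit.} Assume for now that $m_i\le2m$ for all $i$. Let $X'$ be the closure of $U$ in $X\times_SS_R$, and write $G_R=G_R^{\varepsilon_d}$. Take $\Gamma$ in $\cC_{U_0}$. From the formula of Lemma \ref{lem_global}, subtract the formula of Proposition \ref{prop_local} at the points over $B$. This gives
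\[\sum_{x\text{ over }U_0}I_x(m)=a(m)\Big((\omega-G_R)\cdot\Gamma+(B\cdot\Gamma)\big(O(p^{-R/2})+O_R(m^{-1/4})\big)\Big).\]
The sum over $U$ obeys the same formula, because $G_R$ is trivial over $U$.

The curves in $\cC_U-\cC_{U_0}$ have total $B$-degree $o(a(\mm'))$, since the limit in \eqref{eq_lambda} does not depend on the open set. By Lemma \ref{lem_global}, they contribute $o(a(\mm))$ to \eqref{eq_N}. Bounding $N_U$ below by $N_{U_0}$ and above by \eqref{eq_N}, we get
\[\limsup\Big|\frac{N_U(\mm)}{a(\mm)}-\lambda(\omega-G_R)\Big|\ll p^{-R/2},\]
with a constant independent of $R$. So $\lambda(\omega-G_R)$ converges to a limit $c_\varepsilon(X)$, and $N_U(\mm)/a(\mm)$ converges to the same limit. Lemma \ref{lem_G}, applied to the curves in $\cC_{U_0}$, gives $\lambda(\omega)/62\le c_\varepsilon(X)\le\lambda(\omega)$. The required bounds follow from \eqref{eq_omega}.

By symmetry, for each $j$ the ratio has a limit on the region where $m_i\le2m_j$ for all $i$. These $d$ regions cover all tuples. The admissible integers of either sign contain an arithmetic progression, so the regions have arbitrarily large tuples in common. The $d$ limits therefore agree.
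\end{proof}

\section{Application to Picard rank jumps}\label{sec_app}

\begin{proof}[Proof of Theorem \ref{thm_points}]
The upper bound follows by summing \eqref{eq_upper}. For the lower bound, we may assume that $U=Y\setminus B$ is smooth, with $B\ge B_0$. By Lemma \ref{lem_isolated}, the isolated points are then the $E$-independent tuples.

Consider the points $y$ being counted. Let $w_y$ be the total contribution of $y$ to $\sum N_U(\mm)$, the sum being over admissible $m_i\le T$. Theorem \ref{thm_main} gives $\sum_yw_y\gg T^{dn/2}$. Let $n_y$ be the number of vectors of norm at most $T$ in $L_y$, and let $T/t_y$ be the least norm of a nonzero vector. Since $L_y$ has rank at most $b$, we have $n_y\ll t_y^{b/2}$. We claim that
\begin{equation}\label{eq_weight}
w_y\ll(n_y\log2n_y)^d.
\end{equation}

Put $P=\{w\in L_y\otimes\bZ_p:\be w=w\}$, and write $\bar v=p^{c_0}\be v\in P$ for $v\in L_y$. Let $v_1,\dots,v_d$ be independent over $E$. Let $r_i$ be the largest $r$ such that $v_i$ lies in
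\[\Pi_r=\Big\{v\in L_y:\bar v\in p^rP+\sum_{j<i}\bQ_p\bar v_j\Big\}.\]
The span of the $\bar v_i$ has a basis $p^{a_1}w_1,\dots,p^{a_d}w_d$, where the $w_i$ are independent in $P/pP$ and $\sum a_i=\sum r_i$. By Theorem \ref{thm_decay}(2) and the Serre--Tate theorem, on every arc through $y$ some $f_{w_i}$ has order at most $C\ord_\gamma\fm_y$. So $\fm_y^C$ is integral over $(f_{w_1},\dots,f_{w_d})$, and this ideal has multiplicity at most $C^d$. The ideal of the $f_{v_i}$ contains each $f_{w_i}^{p^{a_i}}$. Its multiplicity is therefore at most $C^d\prod p^{r_i}$.

Fix $v_1,\dots,v_{i-1}$ of norm at most $T$. Suppose that $\Pi_r$ has a vector of norm at most $T$ outside their $E$-span. Let $V'$ be the $E$-span of the vectors of norm at most $T$ in the $\cO$-module $\Pi_r$. The lattices $\Pi_r\cap V'\subset L_y\cap V'$ are $T$-spanned, and the index is at least $p^{r-c_0}$. By Lemma \ref{lem_count}(1), $\Pi_r$ has $O(p^{-r}n_y)$ vectors of norm at most $T$. In particular $p^r\ll n_y$. Hence $\sum_{v_i}p^{r_i}\ll n_y\log2n_y$, and \eqref{eq_weight} follows.

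We next bound the contribution of the points with large $t_y$. Given an $E$-subspace of $L_y\otimes\bQ$ of dimension less than $d$, there is a vector $u\in L_y$ of norm at most $T$ outside it. For each $v$, either $v$ or $v+u$ lies outside it. So at least $n_y/2$ vectors of norm at most $4T$ lie outside it. Thus $y$ carries $\gg n_y^{d-1}$ independent tuples with $Q(v_1)=T/t_y$ and $Q(v_i)\le4T$ for $i>1$. By \eqref{eq_upper},
\[\sum_{y:\ t_y\ge t}n_y^{d-1}\ll t^{-n/2}\,T^{dn/2}.\]
Combining this with \eqref{eq_weight} and $n_y\ll t_y^{b/2}$ gives
\[\sum_{y:\ t\le t_y<2t}w_y\ll t^{-1}(\log2t)^d\,T^{dn/2}.\]
Summing over dyadic $t$, we find a constant $t_0$ such that the points with $t_y<t_0$ carry at least half of $\sum w_y$. For these points $w_y$ is bounded by \eqref{eq_weight}. So there are $\gg T^{dn/2}$ of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_K3}]
Shrink $Y^\circ$ and pass to a finite \'etale cover. As in \cite{MST}, the Kuga--Satake construction \cite{MP15} gives a quasi-finite map $Y^\circ\to S$, for a lattice $L$ of signature $(20-\rho,2)$ that is self-dual at $p$. It identifies $L_y$ with the lattice of new classes on $\mathscr X_y$, with $Q(\xi)=-\xi^2/2$, compatibly with deformation along curves. The two notions of admissibility agree. The generic point is ordinary and lies on no special divisor.

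Let $Y$ be the normalization, in $k(Y^\circ)$, of the closure of the image in a projective toroidal compactification of $S$. Suppose that $Y$ meets the boundary. It then does so along a divisor, where $\cA$ has nontrivial unipotent inertia \cite{MP19}. This inertia acts nontrivially on $\bbL$, because the kernel of $\mathrm{GSpin}\to\mathrm{SO}$ is a torus. That contradicts the assumption that the family does not degenerate.

So $Y$ maps to $S$, and Theorems \ref{thm_main} and \ref{thm_points} apply to it. Rigid tuples correspond to isolated points, and over a small open set they are linearly independent by Lemma \ref{lem_isolated}.
\end{proof}

\end{document}
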